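\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage[margin=30mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,dsfont,hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\bP}{\mathbb P}
\newcommand{\1}{\mathds 1}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\fe}{\mathfrak e}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\av}[1]{\langle #1\rangle}
\allowdisplaybreaks

\begin{document}

\title[Gross--Pitaevskii limits with three-body interactions]{The Gross--Pitaevskii limits of Bose gases with repulsive three-body interactions}
\author{Claude}
\date{Autonomous unpublished manuscript}

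\begin{abstract}
We determine all Gross--Pitaevskii limits of a trapped Bose gas in $\R^3$ with repulsive two- and three-body interactions of vanishing range. The potentials may depend on the particle number in an arbitrary way and may have hard cores. If the energy per particle stays bounded then, along a subsequence, the ground state energy and the ground states are described by a functional with nonlinearity $|u|^4g(|u|^2)$, where $g$ is a Bernstein function. Conversely, every Bernstein function occurs. Thus three-body forces produce not only the quintic theory, but also saturating nonlinearities and all powers $|u|^p$ with $4\le p\le6$. For each $0<\alpha<1$ we exhibit a fixed three-body hard core whose energy per volume at low density $\varrho$ is asymptotic to an explicit multiple of $\varrho^{2+\alpha}$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A dilute Bose gas retains very little information about its interaction. For a repulsive pair potential, the energy depends to leading order only on the scattering length \cite{Dys,LY}, and a trapped gas condenses on the minimizers of the Gross--Pitaevskii functional, whose nonlinearity is $|u|^4$ \cite{LSY,LS02,LS06,NRS}. Nam, Ricaud and Triay \cite{NRT} proved the corresponding statement for three-body potentials $NV(N^{1/2}\,\cdot)$, with $V$ bounded and compactly supported. There the nonlinearity is $|u|^6$ and the relevant parameter is a three-body scattering energy. The same parameter governs the low density energy in the thermodynamic limit \cite{NRT2}, also for hard cores \cite{JV} and in the presence of a pair potential \cite{Vis}. Triay and Visconti \cite{TV} derived the associated quintic evolution equation.

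In all these works the interaction has finite scattering energy, and the resulting nonlinearity is a polynomial. This suggests that two- and three-body repulsion always leads to $a|u|^4+b|u|^6$. We show that this is false, and we find the correct statement. Without assuming any scaling law, we prove that the possible nonlinearities are exactly
\[
 a|u|^4+b|u|^6+|u|^4\int_0^\infty\big(1-e^{-s|u|^2}\big)\,\nu(\mathrm ds)
\]
with $a,b\ge0$ and a positive measure $\nu$. The measure is a new scattering datum. It describes pairs whose collision is switched on by the particles around them.

\subsection{Model}
Let $\Omega\subset\R^3$ be open and nonempty, and let
\begin{equation}\label{eq:h}
 h=(-\mathbf i\nabla+A)^2+V_{\rm ext}\quad\text{on }L^2(\Omega)
\end{equation}
be defined by the closure of its quadratic form on $C_c^\infty(\Omega)$. We assume that $A\in L^3_{\rm loc}(\R^3;\R^3)$, that $0\le V_{\rm ext}\in L^\infty_{\rm loc}(\R^3)$, and that $V_{\rm ext}(x)\to\infty$ as $|x|\to\infty$. Then $h$ has compact resolvent.

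For each $N$, let
\begin{equation}\label{eq:pot}
 v_N:(\R^3)^2\to[0,\infty],\qquad V_N:(\R^3)^3\to[0,\infty]
\end{equation}
be Borel functions, invariant under permutations and common translations of their arguments. We assume that there are numbers $R_N\to0$ such that
\begin{equation}\label{eq:range}
 v_N\text{ and }V_N\text{ vanish on configurations of diameter larger than }R_N.
\end{equation}
On $L^2_s(\Omega^M)$ we consider the quadratic form
\[
 H_{M,N}=\sum_{i=1}^Mh_i+U_N,\qquad U_N=\sum_{i<j}v_N(x_i,x_j)+\sum_{i<j<k}V_N(x_i,x_j,x_k).
\]
Its infimum over normalized states is $E(M,N)\in[0,\infty]$. We write $H_N=H_{N,N}$ and $E_N=E(N,N)$. The thermodynamic energy per volume at density $\varrho$ is denoted by $\fe_N(\varrho)$. By this we mean any limit point, as $L\to\infty$, of $L^{-3}E(\lfloor\varrho L^3\rfloor,N)$ with $h$ the Dirichlet Laplacian on $(0,L)^3$.

A \emph{Bernstein function} is a function on $(0,\infty)$ of the form
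\begin{equation}\label{eq:bern}
 g(\rho)=a+b\rho+\int_0^\infty(1-e^{-s\rho})\,\nu(\mathrm ds),
\end{equation}
where $a,b\ge0$ and $\nu$ is a positive measure with $\int\min(s,1)\,\nu(\mathrm ds)<\infty$. It is nondecreasing and concave, so that
\begin{equation}\label{eq:growth}
 \min(\rho,1)\,g(1)\le g(\rho)\le(1+\rho)\,g(1).
\end{equation}
Pointwise limits of Bernstein functions are Bernstein functions \cite[Chapter 3]{SSV}. Hence those with $g(1)\le C$ form a sequentially compact set for locally uniform convergence. Moreover $\rho^2g(\rho)$ is convex, because the second derivative of $\rho^2(1-e^{-\rho})$ is $2-e^{-\rho}(\rho^2-4\rho+2)\ge0$. We define
\[
 \cE_g(u)=\av{u,hu}+\int_\Omega|u|^4g(|u|^2),\qquad e_g(\lambda)=\inf_{\|u\|_2^2=\lambda}\cE_g(u),\qquad e_g=e_g(1).
\]

\subsection{Main results}
The first theorem says that bounded energy alone forces a Gross--Pitaevskii description.

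\begin{theorem}[Ground state energy]\label{thm:energy}
Assume \eqref{eq:pot}--\eqref{eq:range}, and assume that $\limsup_NE_N/N<\infty$ for one operator $h$ as in \eqref{eq:h}. Then there are a Bernstein function $g$ and a subsequence along which
\[
 \lim_{N\to\infty}\frac{E_N}N=e_g\quad\text{for every $h$ as in \eqref{eq:h}},
\]
and
\begin{equation}\label{eq:TL}
 \lim_{N\to\infty}\frac{\fe_N(N\rho)}N=\rho^2g(\rho)\quad\text{for every }\rho>0.
\end{equation}
If $V_N=0$ for all $N$, then $g$ is constant.
\end{theorem}

Let $\gamma_\Psi^{(k)}$ denote the $k$-body density matrix of $\Psi$, normalized to have trace one.

\begin{theorem}[Condensation of approximate ground states]\label{thm:states}
Along the subsequence of Theorem~\ref{thm:energy}, let $\Psi_N$ be normalized states with $\av{\Psi_N,H_N\Psi_N}/N\to e_g$. Then there are a further subsequence and a Borel probability measure $\mu$, supported on the normalized minimizers of $\cE_g$, such that
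\[
 \gamma^{(k)}_{\Psi_N}\to\int|u^{\otimes k}\rangle\langle u^{\otimes k}|\dd\mu(u)\quad\text{in trace norm, for all }k\ge1.
\]
\end{theorem}

If $A=0$ and $\Omega$ is connected, convexity in $|u|^2$ makes the minimizer unique up to a phase, and the condensation is complete. The next theorem shows that the class of nonlinearities cannot be reduced.

\begin{theorem}[Every Bernstein function occurs]\label{thm:all}
For every Bernstein function $g$ there are potentials $V_N$ with values in $\{0,\infty\}$, satisfying \eqref{eq:pot}--\eqref{eq:range} with $v_N=0$, for which the conclusions of Theorems~\ref{thm:energy} and~\ref{thm:states} hold with this $g$ along the full sequence.
\end{theorem}

Non-integer powers already arise from a single potential. Let $d\le r\le r'$ be the side lengths of the triangle $xyz$. For $0<\alpha<1$ put
\[
 V^\alpha(x,y,z)=\begin{cases}\infty&\text{if }d\,(rr')^{3\alpha/2}<1,\\0&\text{otherwise,}\end{cases}
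 \qquad c_\alpha=4\pi\Big(\frac{4\pi}3\Big)^{\alpha}\Gamma(1-\alpha).
\]

\begin{theorem}[Anomalous equation of state]\label{thm:power}
The energy per volume of the Bose gas with the fixed interaction $V^\alpha$ satisfies
\[
 \fe(\varrho)=c_\alpha\,\varrho^{2+\alpha}(1+o(1))\quad\text{as }\varrho\to0.
\]
For $v_N=0$ and $V_N=V^\alpha(N^{(1+\alpha)/(1+3\alpha)}\,\cdot)$, the conclusions of Theorems~\ref{thm:energy} and~\ref{thm:states} hold along the full sequence, with the nonlinearity $c_\alpha|u|^{4+2\alpha}$.
\end{theorem}

For example, the constraint $|x-y|\,|y-z|\,|z-x|\ge1$ gives an energy of order $\varrho^{8/3}$.

\begin{remark}[Comparison with the standard scalings]
The scaling of \cite{LS06} gives a constant $g$, and that of \cite{NRT} gives a linear $g$. We do not recompute their coupling constants. Theorem~\ref{thm:energy} needs a subsequence because nothing relates the potentials for different $N$. Theorem~\ref{thm:power} is compatible with the $\varrho^3$ law of \cite{NRT2,JV}, since the forbidden set of $V^\alpha$ is unbounded in the relative coordinates.
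\end{remark}

\begin{remark}[Origin of the measure $\nu$]
Suppose that two particles repel like hard spheres of diameter $a/N$, but only if a third particle lies in a surrounding ball of volume $s/N$. During the collision the other particles hardly move. At density $N\rho$ the ball is occupied with probability $1-e^{-s\rho}$, and one expects $g(\rho)=4\pi a(1-e^{-s\rho})$. Theorem~\ref{thm:energy} says that, to leading order, every repulsive two- and three-body interaction acts as a superposition of such mechanisms and of their limits $s\to0$ and $s\to\infty$.
\end{remark}

\begin{remark}[Open problems]
We do not derive the time-dependent equation for general $g$. Nor do we treat four-body forces. An interacting quadruple may contain two disjoint colliding pairs, and Lemma~\ref{lem:clump} does not cover this situation.
\end{remark}

\subsection{Ingredients of the proof}
Without a scaling law there is no scattering equation to start from, so the Dyson lemma and the cubic transformation of \cite{NRT} are not available. We use Brownian paths instead.

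\medskip\noindent\emph{Reduction to a survival probability.}
Run a Poisson gas of paths of density $N\rho$ for a short time $t$, and kill it at rate $U_N$. We show that the interaction energy is $-t^{-1}$ times the logarithm of the survival probability. The upper bound follows from the Feynman--Kac formula. The lower bound combines the Donsker--Varadhan variational principle \cite{DV} with the logarithmic Sobolev inequality on small cubes.

\medskip\noindent\emph{Counting collisions.}
Killing triples occur in clumps, because many of them can share a pair of paths. We call such a pair critical. If $m$ is the mass of third paths that kill it, then it contributes $1-e^{-\rho m}$, while isolated triples contribute a term linear in $\rho$. This gives \eqref{eq:bern}. The picture is that of Poisson clumping \cite{Ald}, and we make it rigorous with Janson's interpolation argument \cite{Jan}.

\medskip\noindent\emph{Choice of the critical pairs.}
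The main difficulty is to find the critical pairs of an arbitrary potential, and to exclude clumps organized around a single atypical path. We select the pairs by a convex minimization problem. Its optimality condition bounds the number of critical partners of a path by a functional that is subadditive in time. The Markov property then shows that this number is of order $t$ in $L^2$, so that different clumps overlap only at order $t^2$.

\medskip
The link between scattering lengths and Brownian capacity goes back to Spitzer \cite{Spi} and Kac \cite{Kac}. For large deviations of Brownian particles in Gross--Pitaevskii theory, see \cite{ABK}. Theorems~\ref{thm:energy} and~\ref{thm:all} can be viewed as a many-body counterpart of the compactness and density theorems of Dal Maso and Mosco \cite{DM} for linear Dirichlet problems.

\medskip\noindent\textbf{Organization of the paper.}
Sections~\ref{sec:scat} and~\ref{sec:crit} concern the Poisson gas, and Section~\ref{sec:red} relates it to the Hamiltonian. The energy bounds are proved in Sections~\ref{sec:low} and~\ref{sec:up}. Section~\ref{sec:conv} completes the proofs of Theorems~\ref{thm:energy} and~\ref{thm:states}. Theorems~\ref{thm:all} and~\ref{thm:power} are proved in Section~\ref{sec:ex}.

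\medskip\noindent\textbf{Notation.}
We write $a\wedge b=\min(a,b)$. Constants do not depend on $N$ or $t$ unless this is indicated.

\section{Scattering function}\label{sec:scat}

\subsection{A Poisson gas of paths}
Let $\bP$ be the law of Brownian motion $\omega:[0,1]\to\R^3$ with generator $\Delta$ and $\omega(0)=0$. Let $\pi$ be the measure on paths given by $\int F\dd\pi=N\iint F(x+\omega)\dd x\,\bP(\mathrm d\omega)$. If $F(\omega_1,\dots,\omega_k)$ is invariant under common translations, put
\[
 \av F=\int F\;\bP(\mathrm d\omega_1)\,\pi(\mathrm d\omega_2)\cdots\pi(\mathrm d\omega_k).
\]
This number does not change if the arguments of $F$ are permuted. For $k=1$ we write $\|F\|=\av{F^2}^{1/2}$. For $0<t\le1$ define
\[
 p(\omega_1,\omega_2)=1-e^{-\int_0^tv_N(\omega_1(s),\omega_2(s))\dd s},\qquad
 q(\omega_1,\omega_2,\omega_3)=1-e^{-\int_0^tV_N(\omega_1(s),\omega_2(s),\omega_3(s))\dd s}.
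\]
We write $p_I,q_I$ if $[0,t]$ is replaced by an interval $I$. Under \eqref{eq:range}, $\av p$ and $\av q$ are finite.

A function $r$ on paths is \emph{$\kappa$-bounded} if $0\le r\le\kappa$ and $\int r(x+\omega)\dd x\le\kappa$ for all $\omega$. Let $\eta$ be a Poisson process of paths with intensity $r\pi$, and put
\[
 Z(r)=\E\prod_{\text{pairs in }\eta}(1-p)\prod_{\text{triples in }\eta}(1-q),\qquad \Lambda_{N,t}(r)=-\frac1N\log Z(r).
\]
We use two standard facts \cite[Theorems 4.4 and 20.4]{LP}. Mecke's formula states that
\[
 \E\sum_{e\subset\eta,\,|e|=k}F(e,\eta\setminus e)=\frac1{k!}\int\E F(e,\eta)\,(r\pi)^{\otimes k}(\mathrm de).
\]
Harris' inequality states that two bounded decreasing functions of $\eta$ have nonnegative covariance. It implies that $\Lambda_{N,t}(r)$ is subadditive in the interaction. Clearly $\Lambda_{N,t}(r)$ is nondecreasing in $r$, in $t$ and in the interaction. The empty configuration gives $Z(r)\ge e^{-\kappa N}$.

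Let $0\le\rho\in L^1\cap L^\infty(\R^3)$. A family $(r_t)$, independent of $N$, \emph{approximates} $\rho$ if all $r_t$ are $\kappa$-bounded for one $\kappa$, and $\int|r_t(x+\omega)-\rho(x)|\dd x\to0$ in $\bP$-probability as $t\to0$.

\begin{definition}\label{def:scat}
A sequence of interactions \eqref{eq:pot} has the \emph{scattering function} $g$ if $g$ is a Bernstein function and there is a sequence $t_j\to0$ such that, whenever $(r_t)$ approximates $\rho$,
\[
 \lim_{j\to\infty}\limsup_{N\to\infty}\Big|\frac{\Lambda_{N,t_j}(r_{t_j})}{t_j}-\int_{\R^3}\rho^2g(\rho)\Big|=0.
\]
\end{definition}

\subsection{Counting collisions}
Assume \eqref{eq:range}, and fix $N$, $t$ and $K\ge1$. Let $\cC$ be a symmetric, translation invariant set of pairs of paths, each pair coming within distance $R_N$ at some time in $[0,t]$. Write $\chi=\1_\cC$, $\chi_{ij}=\chi(\omega_i,\omega_j)$, and
\[
 m(\omega_1,\omega_2)=\int q\,\pi(\mathrm d\omega_3),\qquad q_0=q\,(1-\chi_{12})(1-\chi_{13})(1-\chi_{23}),\qquad\theta=\chi\cdot\Big(1\wedge\frac Km\Big).
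\]
We call $\cC$ \emph{$K$-critical} if
\begin{equation}\label{eq:crit}
 \int q_0\,\pi(\mathrm d\omega_3)\le K^{-2}\quad\text{for almost all }(\omega_1,\omega_2).
\end{equation}
To $\cC$ we associate the Bernstein function
\begin{equation}\label{eq:G}
 G(\rho)=\frac12\big\langle1-(1-p)e^{-\rho\chi m}\big\rangle+\frac\rho6\av{q_0}
\end{equation}
and the degree of a path,
\begin{equation}\label{eq:D}
 D(\omega_1)=\int(p+\chi_{12})\,\pi(\mathrm d\omega_2)+\iint(q_0+\theta_{23}\,q)\,\pi(\mathrm d\omega_2)\pi(\mathrm d\omega_3).
\end{equation}
Since $m\wedge1\le2(1-e^{-m})$, we have
\begin{equation}\label{eq:G1}
 \av p+\av{q_0}+\av{\chi\,(m\wedge1)}\le C\,G(1).
\end{equation}

\begin{lemma}[Clumping]\label{lem:clump}
Let $\cC$ be $K$-critical, let $r$ be $\kappa$-bounded, and let $0\le\rho\le\kappa$ with $\int\rho\le\kappa$. Put
\[
 \xi(\omega)=\int|r(x+\omega)-\rho(x+\omega(0))|\dd x+\sup_a\|\rho(\cdot+a)-\rho\|_1,
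\]
where the supremum is over $|a|\le R_N+\max_{s\le t}|\omega(s)-\omega(0)|$. Then
\[
 \Big|\Lambda_{N,t}(r)-\int\rho^2G(\rho)\Big|\le C_\kappa\Big(\frac{G(1)}K+K^2\|D\|^2+K\|D\|\,\|\xi\|\Big).
\]
\end{lemma}

\begin{proof}
Write $r_i=r(\omega_i)$. For a function $\mu\ge0$ of two paths, let
\[
 \cG[\mu]=\frac1{2N}\int r_1r_2\big(1-(1-p)e^{-\mu}\big)\dd\pi^{\otimes2}+\frac1{6N}\int r_1r_2r_3\,q_0\dd\pi^{\otimes3}.
\]
We use this with
\[
 \mu^+=\chi_{12}\int q\,r_3\,\pi(\mathrm d\omega_3),\qquad\mu^-=\theta_{12}\int(1-\chi_{13})(1-\chi_{23})\,q\,r_3\,\pi(\mathrm d\omega_3).
\]
Pairs and triples in $\eta$ are called edges.

\medskip\noindent\textbf{Step 1: $\Lambda_{N,t}(r)\le\cG[\mu^+]$.}
For a triple $e$ put $k_e=q_0$. For a pair $e=\{\omega_1,\omega_2\}$ put
\[
 k_e=1-(1-p)\prod_{\omega\in\eta\setminus e}\big(1-\chi_{12}\,q(\omega_1,\omega_2,\omega)\big).
\]
Let $W_s(\eta)=\prod_e(1-sk_e)$ and $z(s)=\E W_s$ for $0\le s\le1$. Then $z(0)=1$ and $z(1)\le Z(r)$. The $k_e$ are increasing in $\eta$, and $W_s$ is decreasing. Moreover
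\[
 -z'(s)=\E\sum_ek_e\prod_{e'\ne e}(1-sk_{e'})\le\E\sum_ek_e\,W_s(\eta\setminus e).
\]
By Mecke's formula and Harris' inequality, the right side is at most $z(s)\,\E\sum_ek_e=z(s)N\cG[\mu^+]$. Integration gives the claim. This step does not use \eqref{eq:crit}, so the choice $\cC=\emptyset$ also yields
\begin{equation}\label{eq:first}
 \Lambda_{N,t}(r)\le C_\kappa(\av p+\av q).
\end{equation}

\medskip\noindent\textbf{Step 2: the lower bound.}
We now define the weights differently. A pair $e$ has weight $k_e=p$ and is its own \emph{core}. If a triple contains exactly one pair from $\cC$, that pair is its core and $k_e=\theta q$, with $\theta$ evaluated on the core. All other triples have no core and have weight $k_e=q_0$. Define $W_s$ and $z(s)$ as before. Now $z(1)\ge Z(r)$.

Let $Y_{e,s}(\eta)$ be the product of $1-sk_{e'}$ over the edges $e'\ne e$ of $\eta\cup e$ that meet $e$. It is decreasing in $\eta$. Mecke's formula and Harris' inequality give
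\[
 -\frac{z'(s)}{z(s)}\ge\sum_{j=2,3}\frac1{j!}\int k_e\,\E Y_{e,s}\;(r\pi)^{\otimes j}(\mathrm de).
\]
Call two distinct edges \emph{overlapping} if they meet and do not have a common core. Deleting from $Y_{e,s}$ the factors of edges $e'$ that overlap $e$ changes it by at most the sum of their weights. After this deletion, the edges with a given core $\{\omega_1,\omega_2\}$ contribute
\[
 \int_0^1\big(p+\mu^-(1-sp)\big)e^{-s\mu^-}\dd s=1-(1-p)e^{-\mu^-}
\]
to the integral over $s$, and a triple without core contributes $q_0$. Therefore
\[
 \Lambda_{N,t}(r)\ge\cG[\mu^-]-\frac1N\,\E\sum_{e,e'\text{ overlapping}}k_ek_{e'}.
\]

To estimate the last term, we integrate one factor $r$ over the common translation and bound the others by $\kappa$. Since $\theta m\le K\chi$, the total weight of the edges containing a path $\omega$ is at most $CKD(\omega)$. Hence edges sharing exactly one path contribute at most $C_\kappa K^2\|D\|^2$.

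If two overlapping edges share two paths $\omega_1,\omega_2$, then one of them, say $e'$, is a triple which does not have the core $\{\omega_1,\omega_2\}$. By \eqref{eq:crit}, the integral of $k_{e'}$ over its third path is at most $K^{-2}+D(\omega_1)+D(\omega_2)$. Also $\av{k_e}\le CKG(1)$ by \eqref{eq:G1}. These terms thus contribute at most $C_\kappa(G(1)/K+K\|D\|^2)$.

\medskip\noindent\textbf{Step 3: evaluation of $\cG[\mu^\pm]$.}
Let $\rho_1=\rho(\omega_1(0))$. If all $r_i$ are replaced by $\rho_1$, and $\mu^\pm$ by $\rho_1\chi m$, then $\cG[\mu^\pm]$ becomes $\int\rho^2G(\rho)$. We first replace the prefactors $r_i$. For the exponentials, the cases $m\le K$ and $m>K$ give
\begin{multline*}
 |e^{-\mu^\pm}-e^{-\rho_1\chi m}|\le\int\theta_{12}\,q\,|r_3-\rho_1|\,\pi(\mathrm d\omega_3)\\
 +\kappa\chi_{12}\big(D(\omega_1)+D(\omega_2)\big)+\chi_{12}\1_{m>K}\,e^{-K\rho_1}.
\end{multline*}
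The second term contributes at most $C_\kappa\|D\|^2$. The third contributes at most $C_\kappa G(1)/K$, by \eqref{eq:G1} and $\rho^2e^{-K\rho}\le\rho/K$.

All remaining errors are integrals of $C_\kappa N^{-1}|r_j-\rho_1|$ against $p+\chi$ or $q_0+\theta_{12}q$. Where these weights are nonzero, $\omega_1$ and $\omega_j$ come within distance $R_N$ during $[0,t]$. So the integral of $|r_j-\rho_1|$ over the common translation is at most $\xi(\omega_1)+\xi(\omega_j)$. Integrating either weight over all paths but one gives at most $CKD$. The errors are therefore bounded by $C_\kappa K\av{D\xi}\le C_\kappa K\|D\|\|\xi\|$.
\end{proof}

If $r=r_t$ and $(r_t)$ approximates $\rho$, then dominated convergence gives
\begin{equation}\label{eq:xi}
 \lim_{t\to0}\limsup_{N\to\infty}\|\xi\|=0.
\end{equation}
To use Lemma~\ref{lem:clump} we therefore need critical sets with $\|D\|=O(t)$.

\section{Choice of the critical pairs}\label{sec:crit}

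\subsection{Subadditive path functionals}
The following lemma is proved by the usual stopping time argument behind Khas'minskii's inequality.

\begin{lemma}\label{lem:sub}
For compact intervals $I\subset[0,t]$, let $\sigma_I(\omega)\ge0$ be measurable and depend only on the increments of $\omega$ in $I$. Assume that $\sigma_I$ is nondecreasing in $I$ and that $\sigma_{[a,c]}\le\sigma_{[a,b]}+\sigma_{[b,c]}$. Assume also that $\limsup_{|I|\to0}\sigma_I(\omega)\le\eps_0$ for every $\omega$. Then
\[
 \|\sigma_{[0,t]}\|\le C\big(\av{\sigma_{[0,t]}}+\eps_0\big).
\]
\end{lemma}

\begin{proof}
Let $b=2\av{\sigma_{[0,t]}}$ and use the grid $s_i=it/n$. Put $T_0=0$, and let $T_{k+1}$ be the first grid point $s>T_k$ with $\sigma_{[T_k,s]}>b$, if there is one. By independence of increments and Markov's inequality, $T_{k+1}$ exists with conditional probability at most $1/2$, given the path up to time $T_k$. So the last index $J_n$ satisfies $\bP(J_n\ge k)\le2^{-k}$. Subadditivity gives
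\[
 \sigma_{[0,t]}\le(J_n+1)\big(b+\max_i\sigma_{[s_{i-1},s_i]}\big).
\]
Let $n\to\infty$ and use Fatou's lemma.
\end{proof}

\subsection{A variational problem}
In this subsection $v_N$ and $V_N$ are bounded and satisfy \eqref{eq:range}. In particular $m$ is bounded. Let $\delta=K^{-2}$. For symmetric, translation invariant, real functions $y(\omega_1,\omega_2)$ with $\av{y^2}<\infty$, put $Y=y_{12}+y_{13}+y_{23}$ and
\[
 \cQ(y)=\frac\delta2\av{y^2}+\frac16\big\langle q\,(1-Y)_+^2\big\rangle,\qquad\beta(t)=\av p+\inf_y\cQ(y).
\]

\begin{lemma}[Critical pairs]\label{lem:pairs}
The function $\beta$ is continuous, and $\beta(t)\to0$ as $t\to0$. For every $t$ there is a $K$-critical set such that
\[
 \beta(t)\le C\,G(1)\qquad\text{and}\qquad\|D\|\le C_K\,\beta(t).
\]
The constants do not depend on the potentials.
\end{lemma}

\begin{proof}
The functional $\cQ$ is differentiable, strictly convex and coercive. Its minimizer satisfies almost everywhere
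\begin{equation}\label{eq:EL}
 \delta\,y_{12}=\int q'\,\pi(\mathrm d\omega_3),\qquad q'=q\,(1-Y)_+.
\end{equation}
Hence $y\ge0$, and then $y\le1$. For $y\ge0$ we have $(1-Y)_+\le1$. Since $\av{p_I}+\av{q_I}\le C_N|I|$, it follows that $\beta$ is Lipschitz continuous and vanishes at $0$.

Let $\cC=\{y>1/6\}$. By \eqref{eq:EL}, up to a null set, its pairs have $m>0$ and hence come within distance $R_N$. A triple with no pair in $\cC$ has $Y\le1/2$, so $q_0\le2q'$. Thus $\int q_0\,\pi(\mathrm d\omega_3)\le2\delta y_{12}(1-\chi_{12})\le\delta$, and $\cC$ is $K$-critical.

Multiplying \eqref{eq:EL} by $y_{12}$ gives $\delta\av{y^2}=\av{q'Y}/3$, so $\cQ(y)=\av{q'}/6$. The integral in \eqref{eq:EL} is at most $m\wedge1$. Consequently
\[
 \av{q'}\le\av{q_0}+3\av{\chi_{12}\,q'}\le\av{q_0}+3\av{\chi\,(m\wedge1)},
\]
and \eqref{eq:G1} gives $\beta(t)\le CG(1)$.

It remains to bound $D$. The functionals
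\[
 \int p_I(\omega,\omega_2)\,\pi(\mathrm d\omega_2)\qquad\text{and}\qquad\iint\theta_{23}\,q_I(\omega,\omega_2,\omega_3)\,\pi(\mathrm d\omega_2)\pi(\mathrm d\omega_3)
\]
satisfy the hypotheses of Lemma~\ref{lem:sub} with $\eps_0=0$. For $I=[0,t]$ their means are $\av p\le\beta(t)$ and $\av{\theta m}\le K\av\chi\le C_K\beta(t)$. The two other terms of \eqref{eq:D} are at most $C_K\sigma$, where
\[
 \sigma(\omega_1)=\delta\int y_{12}^2\,\pi(\mathrm d\omega_2)+\frac12\iint q\,(1-Y)_+^2\,\pi(\mathrm d\omega_2)\pi(\mathrm d\omega_3),\qquad\av\sigma\le3\beta(t).
\]
Keeping $y$ fixed, define
\[
 \sigma_I(\omega)=\inf_{0\le z\in L^2(\pi)}\Big\{\delta\int z^2\dd\pi+\frac12\int q_I(\omega,\omega_2,\omega_3)\big(1-z(\omega_2)-z(\omega_3)-y_{23}\big)_+^2\dd\pi^{\otimes2}\Big\}.
\]
This is measurable, because $z$ may be restricted to a countable dense set. For $I=[0,t]$ and almost every $\omega$, equation \eqref{eq:EL} says that $z=y(\omega,\cdot)$ is a critical point of the convex functional in braces. Hence $\sigma=\sigma_{[0,t]}$ almost surely.

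By translation invariance, $\sigma_I$ depends only on the increments in $I$. It is nondecreasing in $I$, and $z=0$ gives $\sigma_I\le C_N|I|$. It is subadditive: we have $q_{I\cup J}\le q_I+q_J$, and we may use on $I\cup J$ the maximum of two trial functions for $I$ and $J$. Lemma~\ref{lem:sub} now gives $\|\sigma\|\le C\beta(t)$.
\end{proof}

\section{Reduction to the Poisson gas}\label{sec:red}

The range condition \eqref{eq:range} is not used in this section. A sequence of normalized bosonic states $\Psi_N$ of $M=M_N$ particles \emph{condenses in} $u\ne0$ if $(M/N)\gamma^{(1)}_{\Psi_N}\to|u\rangle\langle u|$ in trace norm.

\subsection{Selecting a condensate}
Suppose that $M/N\to\lambda>0$ and $\av{\Psi_N,H_{M,N}\Psi_N}\le CN$. Since $h$ has compact resolvent, the quantum de Finetti theorem \cite[Section 2]{LNR} gives a subsequence and a probability measure $\mu$ on the unit sphere of $L^2(\Omega)$ such that
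\begin{equation}\label{eq:dF}
 \gamma^{(k)}_{\Psi_N}\to\int|u^{\otimes k}\rangle\langle u^{\otimes k}|\dd\mu(u)\quad\text{in trace norm, for all }k.
\end{equation}

\begin{lemma}\label{lem:select}
In this situation, assume that $\av{\Psi_N,H_{M,N}\Psi_N}\le E(M-k,N)+o(N)$ for every fixed $k$. Then for each $v\in\operatorname{supp}\mu$ there is a sequence condensing in $\sqrt\lambda\,v$ with energies at most $\av{\Psi_N,H_{M,N}\Psi_N}+o(N)$.
\end{lemma}

\begin{proof}
Let $\Psi_{N,k}=(\langle v^{\otimes k}|\otimes1)\Psi_N$. Its squared norm tends to $c_k=\int|\av{v,u}|^{2k}\dd\mu(u)>0$. We have $H_{M,N}\ge1\otimes H_{M-k,N}$, and the latter form commutes with projections acting on the first $k$ particles. Hence
\[
 \big\langle\Psi_{N,k},(H_{M-k,N}-E(M-k,N))\Psi_{N,k}\big\rangle\le\av{\Psi_N,H_{M,N}\Psi_N}-E(M-k,N)=o(N).
\]
After normalization, $\Psi_{N,k}$ therefore satisfies the required energy bound. Its one-body density matrix tends to $c_k^{-1}\int|\av{v,u}|^{2k}|u\rangle\langle u|\dd\mu(u)$. As $k\to\infty$ this tends to $|v\rangle\langle v|$, because $v\in\operatorname{supp}\mu$. Let $k=k_N\to\infty$ slowly.
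\end{proof}

\begin{lemma}\label{lem:exist}
If $M/N\to\lambda>0$ and $E(M,N)\le CN$, then along a subsequence there are states with energies at most $E(M,N)+o(N)$ that condense in some $u$ with $\|u\|_2^2=\lambda$.
\end{lemma}

\begin{proof}
The function $E(\cdot,N)$ is nonnegative and nondecreasing. So there is $M'\in[M-\sqrt N,M]$ with $E(M',N)-E(M'-\lfloor N^{1/4}\rfloor,N)\le CN^{3/4}$. Apply Lemma~\ref{lem:select} to $M'$-particle states of energy at most $E(M',N)+1$.
\end{proof}

\subsection{An entropy inequality}

\begin{lemma}\label{lem:entropy}
Let $\Psi_N$ condense in $u$, with $\av{\Psi_N,H_{M,N}\Psi_N}\le CN$. Let $\rho=(|u|^2\wedge\kappa)\1_Q$, where $\kappa>0$ and $Q$ is a cube. For every $\eps>0$ there is a family $(r_t)$ approximating $\rho$ such that
\[
 \limsup_{t\to0}\limsup_{N\to\infty}\Big(\frac{\Lambda_{N,t}(r_t)}t-\frac{\av{\Psi_N,H_{M,N}\Psi_N}}N\Big)\le\eps-\av{u,hu}.
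\]
\end{lemma}

\begin{proof}
\textbf{Step 1.}
Let $\psi=|\Psi_N|$, extended by zero to $\R^{3M}$. The diamagnetic inequality gives $\int|\nabla\psi|^2\le CN$. Take a real $f\in C_c^\infty(\R^3)$, and put $\varphi=e^f$ and $\varphi_t=e^{t\Delta}\varphi$. Let $S(X)$ be the expectation of $\exp(-\int_0^tU_N)$ for $M$ independent paths starting at $X$, each with density $\varphi(\omega(t))/\varphi_t(\omega(0))$ relative to Brownian motion. We claim that
\begin{equation}\label{eq:DV}
 -\int\psi^2\log S\le t\int\big(|\nabla\psi|^2+U_N\psi^2\big)+\sum_{i=1}^M\int\psi^2\log\frac{\varphi_t}\varphi(x_i).
\end{equation}
By monotone convergence we may assume that $U_N$ is bounded. Then $F_s=e^{s(\Delta-U_N)}\varphi^{\otimes M}$ is bounded above and below, and
\[
 \partial_s\log F=\Delta\log F+|\nabla\log F|^2-U_N.
\]
For smooth compactly supported $\psi$, we multiply by $\psi^2$, integrate by parts and complete the square. This gives $\partial_s\int\psi^2\log F\ge-\int(|\nabla\psi|^2+U_N\psi^2)$. The integrated inequality extends to $\psi\in H^1$. Since $F_t=\varphi_t^{\otimes M}S$ by the Feynman--Kac formula, \eqref{eq:DV} follows.

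\medskip\noindent\textbf{Step 2.}
Divide $Q$ into equal cubes of side $\ell\le t$, with $\ell$ independent of $N$, and keep the cubes $B$ with $\int_B|u|^2>0$. Let $\rho_\ell$ be the average of $|u|^2$ on each of them, and zero elsewhere. Put
\[
 \tilde r_t(\omega)=\rho_\ell(\omega(0))\frac{\varphi(\omega(t))}{\varphi_t(\omega(0))},\qquad r_t(\omega)=\big(\rho_\ell(\omega(0))\wedge\kappa\big)\frac{\varphi(\omega(t))}{\varphi_t(\omega(0))}.
\]
Then $(r_t)$ approximates $\rho$.

Let $S'\ge S$ be defined like $S$, but with the particles starting outside the kept cubes removed. Fix the labels and positions of these particles, and fix the cube of each remaining particle. Let $\mathbf n=(n_B)$ be the resulting occupation numbers. On the corresponding product of cubes, with the uniform probability measure, the logarithmic Sobolev inequality holds with constant $C\ell^2$ in every dimension, by tensorization. Together with the Gibbs variational principle it gives
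\[
 \int\psi^2\log S'\le C\ell^2\int|\nabla\psi|^2+\Big(\int\psi^2\Big)\log\overline{S'},
\]
where the integrals are over this product and $\overline{S'}$ is the mean of $S'$ on it.

Now $\overline{S'}$ is the survival probability of the Poisson gas of intensity $\tilde r_t\pi$, conditioned on the initial occupation numbers $\mathbf n$. Hence $\overline{S'}\le Z(\tilde r_t)/P(\mathbf n)\le Z(r_t)/P(\mathbf n)$, where $P$ is the product of the Poisson laws with means $N\int_B|u|^2$. Summing and integrating over the fixed data, we obtain
\begin{equation}\label{eq:ent}
 N\Lambda_{N,t}(r_t)\le-\int\psi^2\log S+Ct^2N-\int\psi^2\log P(\mathbf n).
\end{equation}
Condensation implies that $n_B/N\to\int_B|u|^2$ in probability under $\psi^2$. There are finitely many cubes and $n_B\le M$. By Stirling's formula, the last term of \eqref{eq:ent} is $o(N)$ for fixed $t$.

\medskip\noindent\textbf{Step 3.}
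Let $\Pi=-\mathbf i\nabla+A$ and $b\in C_c^\infty(\R^3;\R^3)$. Pointwise,
\[
 |\Pi_i\Psi_N|^2\ge|\nabla_i\psi|^2+2b(x_i)\cdot\operatorname{Re}(\overline{\Psi_N}\,\Pi_i\Psi_N)-|b(x_i)|^2\psi^2.
\]
The operator $(h+1)^{-1/2}\,b\cdot\Pi\,(h+1)^{-1/2}$ is compact and $\operatorname{Tr}h\gamma^{(1)}_{\Psi_N}$ is bounded. So $u$ lies in the form domain of $h$, and the expectations of the terms containing $b$ converge. The trap energy is lower semicontinuous. Also, $t^{-1}\log(\varphi_t/\varphi)\to\Delta f+|\nabla f|^2$ uniformly as $t\to0$. By \eqref{eq:DV} and \eqref{eq:ent}, the double limit in the statement is at most
\[
 \int|u|^2\big(\Delta f+|\nabla f|^2\big)-\int\big(2b\cdot j-|b|^2|u|^2\big)-\int V_{\rm ext}|u|^2,\qquad j=\operatorname{Re}(\bar u\,\Pi u).
\]
The infimum of the first integral over $f$ is $-\int|\nabla|u||^2$. (This is elementary for smooth positive densities. The general case follows by convolution with the heat kernel, convexity and lower semicontinuity.) The supremum of the second integral over $b$ is $\int|j|^2/|u|^2$. Since $|\Pi u|^2=|\nabla|u||^2+|j|^2/|u|^2$, suitable choices of $f$ and $b$ finish the proof.
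\end{proof}

\section{Conclusion of the energy lower bound}\label{sec:low}

\begin{theorem}[Existence of the scattering function]\label{thm:compact}
Under the assumptions of Theorem~\ref{thm:energy}, a subsequence of the interactions has a scattering function $g$. If $V_N=0$, then $g$ is constant.
\end{theorem}

\begin{proof}
\textbf{Step 1.}
By Lemmas~\ref{lem:exist} and~\ref{lem:entropy}, after passing to a subsequence there are $\rho^0\ne0$ and a family $(r^0_t)$ approximating it such that
\begin{equation}\label{eq:apriori}
 \limsup_{N\to\infty}\Lambda_{N,t}(r^0_t)\le C_0t\quad\text{for small }t.
\end{equation}
From now on $1/t$ is an integer.

We may assume that the potentials are bounded for each $N$. Indeed, let $p^n,q^n$ correspond to $v_N\wedge n$ and $V_N\wedge n$. For $\kappa$-bounded $r$, this truncation changes $Z(r)$ by at most $C_\kappa N(\av{p-p^n}+\av{q-q^n})$. By dominated convergence we can choose $n=n_N$ so that the sum in parentheses is at most $e^{-N^2}$ for $t=1,1/2,\dots,1/N$. As $Z(r)\ge e^{-\kappa N}$, the truncation affects neither \eqref{eq:apriori} nor Definition~\ref{def:scat}.

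\medskip\noindent\textbf{Step 2.}
Fix an integer $K$. For $0<s\le t$ let $G_s$ and $D_s$ belong to the critical set of Lemma~\ref{lem:pairs} at time $s$. Apply Lemma~\ref{lem:clump} at time $s$ to $r_t^0$ and $\rho^0$. We have $\Lambda_{N,s}\le\Lambda_{N,t}$, and the function $\xi$ at time $s$ is at most the one at time $t$, which we call $\xi_t$. By \eqref{eq:growth}, $\int(\rho^0)^2G_s(\rho^0)\ge cG_s(1)$. If $K$ is large, the error $C_\kappa G_s(1)/K$ can be absorbed. For small $t$ and large $N$ we get
\begin{equation}\label{eq:boot}
 G_s(1)\le C_1t+C_K\big(\beta(s)^2+\beta(s)\|\xi_t\|\big),\qquad0<s\le t,
\end{equation}
with $C_1$ independent of $K$.

Since $\beta(s)\le CG_s(1)$, \eqref{eq:xi} shows that $\beta(s)\le C_2t+C_K\beta(s)^2$ on $(0,t]$, provided that $t$ is small depending on $K$ and that $N$ is large. The function $\beta$ is continuous and starts at zero. If $4C_KC_2t<1$, it therefore cannot reach $2C_2t$. Returning to \eqref{eq:boot}, we conclude that
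\begin{equation}\label{eq:bounds}
 G_t(1)\le2C_1t,\qquad\|D_t\|\le C_Kt\qquad\text{for }t\le t_0(K),\ N\ge N_0(K,t).
\end{equation}

\medskip\noindent\textbf{Step 3.}
By \eqref{eq:bounds}, the functions $G_t/t$ lie in a fixed compact set of Bernstein functions. Choose a subsequence in $N$ along which $G_t/t\to g_{K,t}$ for all of the countably many pairs $(K,t)$. Then choose $t_j\to0$ such that $g_{K,t_j}\to g_K$ for all $K$. If $(r_t)$ approximates $\rho$, then Lemma~\ref{lem:clump}, \eqref{eq:xi} and \eqref{eq:bounds} give
\[
 \limsup_{j\to\infty}\limsup_{N\to\infty}\Big|\frac{\Lambda_{N,t_j}(r_{t_j})}{t_j}-\int\rho^2g_K(\rho)\Big|\le\frac{C_\kappa C_1}K.
\]
Any limit point $g$ of $(g_K)$ is thus a scattering function. If $V_N=0$, all the functions \eqref{eq:G} are constant.
\end{proof}

\begin{theorem}[Energy lower bound]\label{thm:lower}
Let the interactions have the scattering function $g$. If $\Psi_N$ condenses in $u$, then
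\begin{equation}\label{eq:liminf}
 \liminf_{N\to\infty}\av{\Psi_N,H_{M,N}\Psi_N}/N\ge\cE_g(u).
\end{equation}
If $M/N\to\lambda>0$, then $\liminf_NE(M,N)/N\ge e_g(\lambda)$.
\end{theorem}

\begin{proof}
We may assume that the lower limit in \eqref{eq:liminf} is a finite limit. By Lemma~\ref{lem:entropy} and Definition~\ref{def:scat}, it is at least $\av{u,hu}-\eps+\int\rho^2g(\rho)$ with $\rho=(|u|^2\wedge\kappa)\1_Q$. Let $\eps\to0$, $\kappa\to\infty$ and $Q\uparrow\R^3$. The second claim follows from the first and Lemma~\ref{lem:exist}.
\end{proof}

\section{Energy upper bound}\label{sec:up}

\begin{theorem}[Energy upper bound]\label{thm:upper}
Let the interactions have the scattering function $g$. If $M/N\to\lambda>0$, then $\limsup_NE(M,N)/N\le e_g(\lambda)$.
\end{theorem}

\begin{proof}
By \eqref{eq:growth} and the diamagnetic and Sobolev inequalities, $\cE_g$ is continuous on the form domain of $h$. A function $u\in C_c^\infty(\Omega)$ is the limit in this domain of $(|u|-\eps)_+u/|u|$ as $\eps\to0$. It therefore suffices to bound the upper limit by $\cE_g(u)$ for $u=\sqrt\lambda\,w\zeta$ of the following form. The function $w\ge0$ is Lipschitz, has $\|w\|_2=1$, and is compactly supported in an open set $O\Subset\Omega$. The function $\zeta$ is smooth near $\overline O$, with $|\zeta|=1$.

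Let $T=-\Delta+U_N$ on $O^M$, with Dirichlet conditions. The Feynman--Kac formula holds for $T$ by monotone convergence of forms \cite{Sim}, if $e^{-tT}$ is set to zero on the orthogonal complement of the form domain. It gives
\[
 \av{w^{\otimes M},e^{-tT}w^{\otimes M}}=a_t^MP_M,\qquad a_t=\av{w,e^{t\Delta_O}w}\ge e^{-t\|\nabla w\|_2^2}.
\]
Here $P_n$ is the survival probability of $n$ independent paths with law proportional to $r_t\pi$, where
\[
 r_t(\omega)=(1+t^{1/4})\,\lambda\,a_t^{-1}\,w(\omega(0))\,w(\omega(t))\,\1_{\omega([0,t])\subset O}.
\]
The family $(r_t)$ approximates $|u|^2$, and $\int r_t\dd\pi=(1+t^{1/4})\lambda N$. As $P_n$ decreases in $n$, the Poisson tail bound gives $Z(r_t)\le P_M+e^{-c\sqrt t\,N}$ for large $N$. Now take $t=t_j$ with $j$ large. Then $Z(r_t)\ge e^{-CtN}$ by Definition~\ref{def:scat}, and hence $P_M\ge Z(r_t)/2$.

Let $\Psi\ge0$ be the normalization of $e^{-tT/2}w^{\otimes M}$. Jensen's inequality for its spectral measure gives
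\begin{equation}\label{eq:up}
 \av{\Psi,T\Psi}\le-\frac1t\log(a_t^MP_M)\le M\|\nabla w\|_2^2+\frac{N\Lambda_{N,t}(r_t)+\log2}t.
\end{equation}
Let $w_t$ be the normalization of $e^{t\Delta_O/2}w$. Since $U_N\ge0$, we have $\Psi^2\le e^{CtN}(w_t^2)^{\otimes M}$. By superadditivity of relative entropy with respect to a product measure, the one-particle marginal $\rho_\Psi$ of $\Psi^2$ has entropy at most $Ct$ relative to $w_t^2$. Pinsker's inequality shows that $\rho_\Psi\to w^2$ in $L^1$, as $N\to\infty$ and then $j\to\infty$. By \eqref{eq:up}, $\sqrt{\rho_\Psi}$ is bounded in $H^1$, so the convergence also holds weakly in $L^3$.

Finally, the energy of the trial state $\zeta^{\otimes M}\Psi$ is
\[
 \av{\Psi,T\Psi}+M\int_O\big(|A-\mathbf i\bar\zeta\nabla\zeta|^2+V_{\rm ext}\big)\rho_\Psi.
\]
The function in parentheses belongs to $L^{3/2}(O)$. Divide by $N$, use \eqref{eq:up}, and let $N\to\infty$ and then $j\to\infty$. The result is at most $\cE_g(u)$.
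\end{proof}

\section{Convergence of ground states and thermodynamic limit}\label{sec:conv}

In this section we only assume that the interactions have a scattering function $g$. By Theorem~\ref{thm:compact}, this suffices for Theorems~\ref{thm:energy} and~\ref{thm:states}. The range condition is used only for the upper bound in \eqref{eq:TL}. Theorems~\ref{thm:lower} and~\ref{thm:upper} give, for every $h$,
\begin{equation}\label{eq:conv}
 E(M,N)/N\to e_g(\lambda)\quad\text{whenever }M/N\to\lambda>0.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:states}]
Choose a subsequence such that \eqref{eq:dF} holds. By \eqref{eq:conv}, the hypothesis of Lemma~\ref{lem:select} is satisfied. That lemma and \eqref{eq:liminf} give $\cE_g(v)\le e_g$ for all $v\in\operatorname{supp}\mu$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:energy}]
It remains to prove \eqref{eq:TL}. Write $\Phi(\rho)=\rho^2g(\rho)$.

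For the upper bound, fill the box with Dirichlet cubes of side $\ell$, separated by corridors of width $1>R_N$. Put $\lceil N\rho(\ell+2)^3\rceil$ particles in each cube. Removing the excess particles can only lower the energy. By \eqref{eq:conv}, the upper limit of $\fe_N(N\rho)/N$ is at most $(\ell+1)^{-3}e_g(\rho(\ell+2)^3)$, with $e_g$ computed in one cube. A trial function that is constant outside a boundary layer of width one bounds this by $\Phi(\rho)+o(1)$ as $\ell\to\infty$.

For the lower bound we may assume $g\ne0$. Choose a partition of unity $\sum_i\phi_i^2=1$ with $\sum_i|\nabla\phi_i|^2\le C/\ell$, subordinate to the cubes of side $\ell+2\sqrt\ell$ centered on $\ell\mathbb Z^3$. Let $E_Q(n)$ be the Dirichlet energy of $n$ particles in such a cube $Q$. Apply the IMS formula to every particle, and drop the interactions between different groups. This bounds the energy of $M$ particles from below by
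\[
 \min_{\sum n_i=M}\sum_iE_Q(n_i)-CM/\ell.
\]
Let $\mu=\Phi'(\rho)$ and $P=\mu\rho-\Phi(\rho)\ge0$. We claim that, as $N\to\infty$ and uniformly in $n$,
\begin{equation}\label{eq:tangent}
 E_Q(n)\ge\mu n-NP|Q|-o(1)(N+n).
\end{equation}
By convexity, $e_g(\lambda)\ge|Q|\Phi(\lambda/|Q|)\ge\mu\lambda-P|Q|$. So \eqref{eq:conv} gives \eqref{eq:tangent} for $n\le2\lambda_0N$, for any fixed $\lambda_0$. Choose $\lambda_0$ so that $|Q|\Phi(\lambda/|Q|)\ge\mu\lambda$ for $\lambda\ge\lambda_0$. Larger $n$ can be split into groups of sizes between $\lambda_0N$ and $2\lambda_0N$, up to rounding. Since $E_Q$ is superadditive, this proves \eqref{eq:tangent} in general.

Summing over the cubes, we obtain
\[
 \liminf_{N\to\infty}\fe_N(N\rho)/N\ge\mu\rho-P|Q|\ell^{-3}-C\rho/\ell.
\]
The right side tends to $\Phi(\rho)$ as $\ell\to\infty$.
\end{proof}

\section{Hard cores with prescribed scattering function}\label{sec:ex}

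\subsection{A basic family}
A \emph{profile} is a continuous nonincreasing function $S:[0,\infty)\to[0,\infty)$ with $\{S>0\}=[0,a_0)$ for some $0<a_0<\infty$. Let $F_N(S)$ be the open set of triples that can be labelled $x,y,z$ so that
\begin{equation}\label{eq:FS}
 \tfrac{4\pi}3N|z-x|^3<S(N|x-y|).
\end{equation}
These triples have diameter $O(N^{-1/3})$.

\begin{lemma}\label{lem:example}
Let $v_N=0$, and let $V_N$ be infinite on $F_N(S)$ and zero elsewhere. Then Definition~\ref{def:scat} holds, for every sequence $t_j\to0$, with
\[
 g_S(\rho)=4\pi\int_0^\infty\big(1-e^{-\rho S(a)}\big)\dd a.
\]
\end{lemma}

\begin{proof}
For Brownian motion with generator $\Delta$, the Wiener sausage of radius $b$ up to time $t$ has mean volume \cite{Spi}
\begin{equation}\label{eq:sausage}
 4\pi bt+8b^2\sqrt{\pi t}+\tfrac{4\pi}3b^3.
\end{equation}
Let $\mathfrak a=N\min_{s\le t}|\omega_1(s)-\omega_2(s)|$. The relative motion has generator $2\Delta$, so
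\begin{equation}\label{eq:law}
 \av{\1_{\mathfrak a<a}}\to8\pi at\quad\text{as }N\to\infty.
\end{equation}

Take $\cC=\{\mathfrak a<a_0\}$. Then $q_0=0$, so $\cC$ is $K$-critical for every $K$. Lemma~\ref{lem:sub} applies to the two functionals
\[
 \pi\{\omega_2:N\min_I|\omega-\omega_2|<a_0\}\qquad\text{and}\qquad\int\theta_{23}\,q_I(\omega,\omega_2,\omega_3)\dd\pi^{\otimes2}.
\]
We may take $\eps_0=CN^{-2}$, because the relative positions concerned lie in compact sets of volume $O(N^{-3})$ in $\R^3$ and $O(N^{-4})$ in $\R^6$, respectively. For $I=[0,t]$ the means are at most $K\av\chi$. Hence $\limsup_N\|D\|\le C_Kt$.

Next we compute $m$ on $\cC$. At the time of closest approach, the third paths satisfying \eqref{eq:FS} with $x=\omega_1$, $y=\omega_2$ have $\pi$-measure $S(\mathfrak a)$. Thus $m\ge S(\mathfrak a)$.

For the converse, let $T$ be the first time at which $N|\omega_1-\omega_2|\le a_0$. Call the pair regular if this inequality fails at all times after $T+1/N$, and both paths move by at most $N^{-2/5}$ during $[T,T+1/N]$. By the strong Markov property, the first condition fails with conditional probability $O(N^{-1/2})$ and the second with conditional probability $o(1)$. So the irregular pairs contribute $o(1)$ to $\av\chi$.

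Consider a regular pair and a third path that kills it. Either the third path comes within $a_0/N$ of $\omega_1$ or $\omega_2$, or during $[T,T+1/N]$ it visits the ball around $\omega_1(T)$ of radius $(3S(\mathfrak a)/(4\pi N))^{1/3}+CN^{-2/5}$. By \eqref{eq:sausage},
\[
 m\le S(\mathfrak a)+o(1)+D(\omega_1)+D(\omega_2).
\]
With \eqref{eq:law} we obtain $\limsup_N|G(\rho)-t\,g_S(\rho)|\le C_K\rho\,t^2$. Now apply Lemma~\ref{lem:clump}, divide by $t$, and let $N\to\infty$, $t\to0$ and $K\to\infty$ in this order.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:all}}
Take $\Omega=\R^3$ and $A=0$. Consider the countable family of traps $|x|^2+W+\|W\|_\infty$, where $W$ runs through a countable dense subset of $C_0(\R^3)$.

The numbers $e_g$ for these traps determine $g$. Indeed, the functional
\[
 \rho\mapsto\int\big(|\nabla\sqrt\rho|^2+|x|^2\rho+\rho^2g(\rho)\big)
\]
on probability densities, extended by $+\infty$ to all finite signed measures, is convex and has weak-$*$ compact sublevel sets. By the Fenchel--Moreau theorem it is determined by its Legendre transform on $C_0(\R^3)$. This transform is Lipschitz continuous, so it is determined by our countable family. Hence $\int\rho^2g(\rho)$ is determined whenever $\sqrt\rho\in C_c^\infty$ is normalized. Approximating normalized indicator functions of balls recovers $g$.

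Finite sums $\sum_ic_i(1-e^{-s_i\rho})$ with $c_i,s_i>0$ are pointwise dense in the Bernstein functions. Each is of the form $g_S$ with a step function $S$, and is therefore a limit of $g_S$ with profiles $S$. Given $g$, choose profiles $S_k$ with $g_{S_k}\to g$. Then $e_{g_{S_k}}\to e_g$ for each trap. The upper bound follows from \eqref{eq:growth} and dominated convergence. The lower bound follows from $L^2$-compactness of the minimizers and Fatou's lemma.

By Lemma~\ref{lem:example} and \eqref{eq:conv}, we can let $k=k_N\to\infty$ so slowly that the hard cores $F_N(S_{k_N})$ satisfy \eqref{eq:range} and $E_N/N\to e_g$ for all traps in the countable family. By Theorem~\ref{thm:compact}, every subsequence has a further subsequence with some scattering function. By \eqref{eq:conv} and the uniqueness just proved, that function is $g$. The results of Section~\ref{sec:conv} now give the theorem. \qed

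\subsection{Proof of Theorem~\ref{thm:power}}
The rescaled potential forbids the triples with $d(rr')^{3\alpha/2}<N^{-1-\alpha}$. Let $U_N$ be its interaction. Let $U_N^+\ge U_N$ consist of a pair hard core of diameter $N^{-1-\alpha/2}$, together with the forbidden triples that have $d\ge N^{-1-\alpha/2}$. These triples have $r<N^{-1/6}$, so $U_N^+$ satisfies \eqref{eq:range}. Put $S_\alpha(a)=\frac{4\pi}3a^{-1/\alpha}$. Then
\[
 4\pi\int_0^\infty\big(1-e^{-\rho S_\alpha(a)}\big)\dd a=c_\alpha\rho^\alpha.
\]
We show that both $U_N$ and $U_N^+$ have this scattering function.

\medskip\noindent\emph{Lower bound.}
Let $S\le(1-\eps)S_\alpha$ be a profile. For a triple satisfying \eqref{eq:FS}, the numbers $a=N|x-y|$ and $s=N^{1/3}|z-x|$ are bounded, and $as^{3\alpha}\le(1-\eps)^\alpha$. Hence, for large $N$,
\[
 N^{1+\alpha}d\,(rr')^{3\alpha/2}\le a\,(s+aN^{-2/3})^{3\alpha}<1.
\]
So $U_N$ dominates the hard core $F_N(S)$. We apply Lemma~\ref{lem:example} and let $S\uparrow S_\alpha$.

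\medskip\noindent\emph{Upper bound.}
Fix $b>1$ and a profile $S\le S_\alpha$ that equals $S_\alpha$ on $[1/b,b]$. A forbidden triple satisfies $\frac{4\pi}3Nr^3<S_\alpha(Nd)$. For large $N$, $U_N^+$ is therefore dominated by the sum of three interactions: the pair hard core of diameter $1/(bN)$, the hard core $F_N(S)$, and the hard core $F'$ formed by the forbidden triples with $Nd>b$.

The first has $\av p=8\pi t/b+o(1)$ by \eqref{eq:law}. Up to relabelling, $F'$ is covered by the sets
\[
 \{|x-y|\le2d_j,\ |z-x|\le r_j\},\qquad d_j=2^jb/N,\quad r_j^3=(2^jb)^{-1/\alpha}/N,
\]
with $j\ge0$ and $d_j\le r_j$. Cut $[0,t]$ into intervals of length at most $d_j^2$. During one such interval, the $j$-th set sweeps out a mean volume at most $Cd_j^3r_j^3$ in the relative coordinates. So, for $F'$,
\[
 \av q\le CN^2\sum_j(1+td_j^{-2})\,d_j^3r_j^3\le C_\alpha\,b^{1-1/\alpha}\,(t+N^{-2/3}).
\]
By subadditivity in the interaction, \eqref{eq:first} and Lemma~\ref{lem:example}, the interaction $U_N^+$ satisfies
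\[
 \limsup_{t\to0}\limsup_{N\to\infty}\frac{\Lambda_{N,t}(r_t)}t\le c_\alpha\int\rho^{2+\alpha}+C_{\kappa,\alpha}\big(b^{-1}+b^{1-1/\alpha}\big)
\]
whenever $(r_t)$ approximates $\rho$. Let $b\to\infty$.

\medskip
Section~\ref{sec:conv} now gives the conclusions of Theorems~\ref{thm:energy} and~\ref{thm:states} for $U_N$, where the upper bound in \eqref{eq:TL} is taken from $U_N^+$. Finally, let $\ell_N=N^{-(1+\alpha)/(1+3\alpha)}$ and $\varrho_N=N\ell_N^3=N^{-2/(1+3\alpha)}$. Scaling and \eqref{eq:TL} with $\rho=1$ give
\[
 \fe(\varrho_N)=\ell_N^5\,\fe_N(N)=c_\alpha N\ell_N^5(1+o(1))=c_\alpha\varrho_N^{2+\alpha}(1+o(1)).
\]
The upper and lower thermodynamic limits are nondecreasing in the density, and $\varrho_{N+1}/\varrho_N\to1$. The asymptotic formula therefore holds as $\varrho\to0$ through all values. \qed

\end{document}
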